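# Regularity of Brakke flows near triple and tetrahedral junctions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an integral Brakke flow, of any dimension and codimension, that is weakly close to a static multiplicity-one triple junction is smoothly close to it, up to and including the edge. No a priori regularity and no structural hypothesis is assumed. The same method gives $C^{1,\alpha}$ regularity of multiphase flows near the tetrahedral cone. As a consequence, clusters satisfying Plateau's laws evolve regularly for a short time.

## 1. Introduction

We consider $n$-dimensional integral Brakke flows $\mathcal M=(\mu_t)$ in $\mathbb R^{n+k}$. Let $\Theta(\mathcal M,X)$ be the Gaussian density at $X=(p,t)$, let $O=(0,0)$, and put
$$M_t=\{p:\Theta(\mathcal M,(p,t))\ge1\},\qquad P_r(X)=B_r(p)\times(t-r^2,t],\qquad P_r=P_r(O).$$
A point is *regular* if the flow is smooth with multiplicity one in a full space-time neighbourhood of it. A flow is *unit regular* if all points of density one before the final time are regular.

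We study two cones, each also regarded as a static multiplicity-one flow.

* The **triple junction** $\mathbf Y$ has an $(n-1)$-dimensional spine $L$ and three faces $\mathbf H_i=\mathbb R_{\ge0}w_i+L$. Here $w_1,w_2,w_3\in L^\perp$ are unit vectors with sum zero. Its density is $\Theta_{\mathbf Y}=3/2$.
* The **tetrahedral cone** $\mathbf T$ is defined for $k=1$ and $n\ge2$. It has an $(n-2)$-dimensional spine $L$, four edges $\mathbb R_{\ge0}a_i+L$, and six faces $\mathbb R_{\ge0}a_i+\mathbb R_{\ge0}a_l+L$. Here $a_1,\dots,a_4\in L^\perp$ are unit vectors at mutual angle $\theta=\arccos(-1/3)$. Its density is $\Theta_{\mathbf T}=3\theta/\pi=1.824\ldots$

For $\mathbf C\in\{\mathbf Y,\mathbf T\}$ we write $\mathcal M_j\Rightarrow\mathbf C$ in $P_R$ if the flows converge weakly to $\mathbf C$ in $B_R\times(-R^2,0)$ and $\operatorname{dist}(q,M^j_0)\to0$ for all $q\in\mathbf C\cap B_R$. The second condition only excludes the sudden vanishing of a face just before time $0$.

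### Previous results

For stationary varifolds, regularity near $\mathbf Y$ is due to Simon [S1]. Regularity near $\mathbf T$ is due to Taylor [Ta] for soap films in $\mathbb R^3$, and to Colombo, Edelen and Spolaor [CES] for varifolds under a no-holes hypothesis. For flows near $\mathbf Y$ the following is known.

* Tonegawa and Wickramasekera [TW] proved $C^{1,\alpha}$ regularity when $n=k=1$.
* Schulze and White [SW] proved that weak convergence to $\mathbf Y$ is smooth, provided the flows are already smooth with triple edges. They extended this to *$Y$-regular* flows. These are unit-regular flows that are *assumed* to be smooth near every point with a static $\mathbf Y$ tangent flow.
* Stuvard and Tonegawa [ST3] proved $C^{1,\alpha}$ regularity in all dimensions, also with forcing, under a structural assumption (A6) on one-dimensional slices. They verified (A6) for multiphase flows and for flows of currents mod 3. They left open whether an unconditional theorem holds.
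* Krummel [K] proved smoothness up to the edge for flows known to be $C^{2,\alpha}$.

I know of no regularity theorem for flows near $\mathbf T$. Short-time existence of regular flows of clusters with $n\geq 2$ was known without tetrahedral points [F, DGK, SW]. The case with such points is recorded as open in [HL].

### New results

**Theorem A.** *Let $n,k\ge1$, and let $\mathcal M_j$ be arbitrary integral Brakke flows in $P_2$ that converge weakly to $\mathbf Y$. Then the convergence is smooth on compact subsets of $B_2\times(-4,0)$. It is smooth on compact subsets of $P_2$, that is, up to the final time, under any one of these conditions:*

1. *$\mathcal M_j\Rightarrow\mathbf Y$ in $P_2$;*
2. *the $\mathcal M_j$ are unit regular;*
3. *$\Theta(\mathcal M_j,O)\ge3/2$.*

Smooth convergence means that locally, for large $j$, the measure $\mu^j_t$ is the area measure of three sheets $F^j_i(\mathbf H_i,t)$. The sheets move by mean curvature and meet at $120^\circ$ along their common boundary. The maps $F^j_i$ tend to the inclusions in $C^\infty$ up to the boundary.

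Thus Theorem A removes the regularity hypothesis from the main theorem of [SW]. For unforced flows it also removes (A6) from [ST3] and improves $C^{1,\alpha}$ to $C^\infty$. Applying it to blow-up sequences gives:

**Corollary.** *An integral Brakke flow is smooth with a triple edge near every point that has a static $\mathbf Y$ as a tangent flow. In particular, every unit-regular flow is $Y$-regular.*

A flow of hypersurfaces in $\Omega\times I$ is *separating* if no closed curve in $\Omega$ meets some $M_t$ exactly once, transversally and at a regular point. The multiphase flows of [ST2] are separating (see Section 8).

**Theorem B.** *Let $0<\alpha<\pi/\theta-1=0.644\ldots$, and let $\mathcal M_j$ be separating integral Brakke flows in $P_2$ that converge weakly to $\mathbf T$. Then the convergence is $C^{1,\alpha}$ on compact subsets of $B_2\times(-4,0)$. If $\mathcal M_j\Rightarrow\mathbf T$, it is $C^{1,\alpha}$ on compact subsets of $P_2$.*

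Here $C^{1,\alpha}$ convergence has the following local meaning. Call the spine, the closed edges and the closed faces the *strata* of the cone. For large $j$, the measure $\mu_t^j$ is the area measure of a union of closed sets $\Sigma^j_t$, one for each stratum $\Sigma$. These sets converge to the strata and have the same intersection and boundary relations. Each $\Sigma_t^j$ is a region in the graph of a function over the linear span $\langle\Sigma\rangle$, and these functions tend to zero in the parabolic $C^{1,\alpha}$ norm. At points of $L^j_t$ the tangent cone is congruent to the model cone. Elsewhere the flow is smooth with triple edges.

A *Plateau flow* is one that, near each point of its support, is smooth, or smooth with a triple edge, or a $C^{1,\alpha}$ perturbation of a copy of $\mathbf T$ in this sense.

A *Plateau cluster* is a compact set $\Gamma\subset\mathbb R^{n+1}$ with two properties. Near each of its points, $\Gamma$ is the image of a hyperplane, $\mathbf Y$ or $\mathbf T$ under a $C^1$ diffeomorphism that takes $0$ to that point and whose differential at $0$ is an isometry. Also, the two sides of each face lie in different components of $\mathbb R^{n+1}\setminus\Gamma$.

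**Theorem C.** *For every Plateau cluster $\Gamma$ there are $t_*>0$ and a Brakke flow with $\mu_0=\mathcal H^n\llcorner\Gamma$ that is a Plateau flow for $0<t<t_*$. It attains $\Gamma$ in $C^1$ in the following sense. If $t_j\downarrow0$ and $p_j\in\Gamma\cup M_{t_j}$, then $t_j^{-1/2}(M_{t_j}-p_j)$ and $t_j^{-1/2}(\Gamma-p_j)$ subconverge locally in $C^1$ to the same cone.*

We do not treat forcing terms, and we make no uniqueness claim in Theorem C.

### Method

Simon's non-concentration estimates use a quantitative form of monotonicity, and their parabolic version is where [ST3] needs (A6). We use only the equality case of monotonicity.

Our key estimate (Proposition 5.1) concerns a flow within distance $\varepsilon$ of $\mathbf C$. At scale $s$ around any point of density at least $\Theta_{\mathbf C}$, such a flow is within $C\varepsilon s^{3/4}$ of a *translate* of $\mathbf C$. Because $3/4<1$, the best constant is finite a priori. It can therefore be bounded by blowing up at an almost maximal point, as in [S2] and [W2]. Because $3/4>1/2$, the blown-up flows have quadratically small area excess. This yields the boundary condition for the linearised problem, which closes the argument.

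## 2. Preliminaries

Throughout, $\mathbf C\in\{\mathbf Y,\mathbf T\}$ and $m=\dim L$. We write $p=x+y$ with $x\in L^\perp$ and $y\in L$, and put $\|(p,t)\|=\max(|p|,|t|^{1/2})$. We fix $\alpha\in(0,1)$. When $\mathbf C=\mathbf T$, we assume that $\alpha<\pi/\theta-1$ and that all flows are separating.

Statements about sequences hold for large $j$, with constants independent of $j$. We replace $\mu_t$ by its left limit in $t$, which affects only countably many times. The flow $\mathcal M^{X,r}$ is obtained by translating $X$ to $O$, dilating parabolically by $1/r$, and restricting to $t\le0$.

We use the following standard facts. For (F1)–(F3) see [B, E, I, W1].

**(F1)** Integral Brakke flows with locally bounded mass are weakly compact. For almost every $t$, the mean curvature $\vec H$ is perpendicular to the tangent planes.

**(F2)** Local mass bounds give local area-ratio bounds. The space-time support is $\{\Theta\ge1\}$, and $\Theta$ is upper semicontinuous jointly in the flow and the point, including at the final time. If an ancient flow has entropy at most $\Theta(\mathcal M,X)$, it is backwardly self-similar about $X$. (The entropy is the supremum of all Gaussian density ratios.)

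**(F3)** If $\mu_t(B_r(p))=0$, then $p\notin M_{t'}$ for $t<t'<t+r^2/(2n)$.

**(F4) Brakke's theorem up to the final time** [ST1, DGS]. Suppose that flows in $\Omega\times(a,0]$ converge weakly to a static multiplicity-one plane $E$, with $E\cap\Omega$ connected. Then they converge smoothly on compact subsets of $\Omega\times(a,0)$. If some point of $E\cap\Omega$ is a limit of points of $M^j_0$, they converge smoothly on compact subsets of $\Omega\times(a,0]$. All derivatives of the graph functions are bounded by constants times the sup norm on a slightly larger set.

**(F5) Stratification** [W1]. Outside a set of parabolic Hausdorff dimension at most $m+1$, every point of the support has a tangent flow of one of two kinds. Either it is a static cone invariant along an $m$-dimensional subspace, or it is invariant along an $(m+2)$-dimensional subspace of $\mathbb R^{n+k}$.

By (F4), the second condition in the definition of $\Rightarrow$ need only be checked at one point of each open face. It holds automatically if time $0$ is replaced by an earlier time. So for Theorem B, and for Theorem A apart from cases 2 and 3, it suffices to assume $\mathcal M_j\Rightarrow\mathbf C$ in $P_2$ and to prove the conclusion in some fixed smaller cylinder $P_r$. The general statements follow by covering and scaling.

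By (F2) and (F4), a curve that violates the separating property also violates it at nearby times and for nearby flows. Hence the property need only be checked for almost every $t$, and it passes to weak limits. It clearly passes to restrictions and rescalings.

For $E\subset\mathbb R^{n+k}$ and a space-time set $U$, let $d(\mathcal M,E;U)$ be the least $\varepsilon$ such that, for all $(p,t)\in U$,
$$p\in M_t\implies\operatorname{dist}(p,E)\le\varepsilon,\qquad p\in E\implies\operatorname{dist}(p,M_t)\le\varepsilon .$$
Given a sequence $\mathcal M_j$ and $Z=(z,t)$, put
$$\mathcal D_j=\{X:\Theta(\mathcal M_j,X)\ge\Theta_{\mathbf C}\},\qquad \omega_j(Z,s)=d(\mathcal M_j,z+\mathbf C;P_s(Z)).$$

**Lemma 2.1.** *Let $\mathcal M_j\Rightarrow\mathbf C$ in $P_R$, and let $R'<R$.*

(a) *$d(\mathcal M_j,\mathbf C;P_{R'})\to0$, and $|x|\to0$ uniformly on $\mathcal D_j\cap P_{R'}$.*

(b) *If $X_j\in P_{R'}$ and $r_j\to0$, every subsequential limit of $\mathcal M_j^{X_j,r_j}$ has entropy at most $\Theta_{\mathbf C}<2$.*

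(c) *Let $P_{r_j}(X_j)\subset P_{R'}$, and let $\mathcal M_j'$ be a rotation of $\mathcal M_j^{X_j,r_j}$. If $d(\mathcal M_j',\mathbf C;P_1)\to0$, then $\mathcal M_j'\Rightarrow\mathbf C$ in $P_1$.*

(d) *If $d(\mathcal M_j,\mathbf C;P_R)\le\varepsilon_j$, then $|x|\le C\varepsilon_j$ on $\mathcal D_j\cap P_{R'}$.*

*Proof.* Part (a) follows from upper semicontinuity and (F4).

(b) We may assume $X_j\to X$. By localised monotonicity, a Gaussian ratio of $\mathcal M_j$ with centre tending to $X$ and scale tending to $0$ is asymptotically bounded by the localised ratio at any fixed small scale. Let $j\to\infty$, and then let that scale tend to $0$. The resulting bound is $\Theta(\mathbf C,X)\le\Theta_{\mathbf C}$.

(c) A subsequential limit has support $\mathbf C$ at all times in $(-1,0)$. Since $\vec H$ is normal, for almost every $t$ the multiplicity is a constant integer on each open face. It is nonzero by (F3). It is less than $2$, by (b) if $r_j\to0$ and trivially otherwise. The condition at time $0$ is part of the hypothesis.

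(d) Suppose $(x_j+y_j,t_j)\in\mathcal D_j\cap P_{R'}$ and $|x_j|/\varepsilon_j\to\infty$. By (a) and (c), the rescalings about $(y_j,t_j)$ at scale $2|x_j|$ satisfy $\Rightarrow\mathbf C$ in $P_1$. They have points of density at least $\Theta_{\mathbf C}$ with $|x|=1/2$, contradicting (a). ∎

**Order of the proof.** Sections 3–6 use regularity off the spine, in the following form.

**(R)** *If $\mathcal M_j\Rightarrow\mathbf C$ in $P_R$, the convergence is smooth on each compact subset of $P_R\setminus(L\times\mathbb R)$. There the faces and edges of $\mathcal M_j$ are graphs over the spans of those of $\mathbf C$, with $C^l$ norms at most $C\,d(\mathcal M_j,\mathbf C;P_R)$. The constant depends only on $n,k,l,R$ and the compact set.*

For $\mathbf Y$, this is (F4). We first carry out Sections 3–7 for $\mathbf Y$. Proposition 7.1 then gives (R) for $\mathbf T$, and Sections 3–6 apply to $\mathbf T$.

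Suppose that for each $j$ we have a family of rescalings as in Lemma 2.1(c), with $d\to0$ uniformly over the family. Then (R) applies to the whole family simultaneously for large $j$. Otherwise we could select a sequence of counterexamples.

**Lemma 2.2.** *There are $\eta_0,C>0$ with the following property. If $\mathbf C'$ is congruent to $\mathbf C$, and $\mathbf C\cap B_1$ lies within distance $\eta\le\eta_0$ of $\mathbf C'$, then $\mathbf C'=b+Q\mathbf C$ for a rotation $Q$ and a vector $b$ with $|b|+|Q-\mathrm{Id}|\le C\eta$.*

*Proof.* By compactness, $(b,Q)$ can be chosen to tend to $(0,\mathrm{Id})$ as $\eta\to0$. Choose it in a fixed slice transverse to the stabiliser of $\mathbf C$. If the linear bound failed, normalising would give a Killing field that is tangent to every face but is not in the Lie algebra of the stabiliser. This is impossible: its flow preserves all the face planes and their intersections, and hence preserves $\mathbf C$. ∎

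The next lemma is part of the classical classification of equiangular nets (see [Ta]). We include a short proof.

**Lemma 2.3.** *Consider a stationary integral $n$-cone of density less than $2$. If it is invariant along an $(n-1)$-dimensional subspace, it is a plane or a copy of $\mathbf Y$. If $k=1$ and it is invariant along an $(n-2)$-dimensional subspace, it is a plane or a copy of $\mathbf Y$ or $\mathbf T$. In all cases it has multiplicity one.*

*Proof.* In the first case the cone is a balanced union of at most three half-planes, and the claim follows.

In the second case the cross-section is the cone over a finite geodesic net in $S^2$ [AA]. By the first case, the net has multiplicity one and only $120^\circ$ triple vertices. Its complementary regions are therefore convex. If there are no vertices, it is a great circle. Otherwise, by Gauss–Bonnet, a region with $q$ corners has area $(6-q)\pi/3$, where $2\le q\le5$. If one region is a lune, so are its neighbours, and we obtain $\mathbf Y$.

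Assume there is no lune. The density is the area-weighted mean, over the regions, of perimeter divided by area. Triangles have sides $\theta$, so for them this ratio is $\Theta_{\mathbf T}$. By the spherical isoperimetric inequality it is at least $\sqrt5$ for quadrilaterals and at least $\sqrt{11}$ for pentagons.

With at most two triangles, the density is at least $(\Theta_{\mathbf T}+\sqrt5)/2>2$. With exactly three there must be a pentagon, and the density is at least $\frac34\Theta_{\mathbf T}+\frac16\sqrt5+\frac1{12}\sqrt{11}>2$. Four triangles give $\mathbf T$. ∎

## 3. No holes

For $\mathbf Y$, the next lemma is the parity argument used in [S1, SW, ST3]. For $\mathbf T$, compare [CES]. This is the only place where the separating property is used in the proof of Theorem B.

**Lemma 3.1.** *Let $\mathcal M_j\Rightarrow\mathbf C$ in $P_R$, and let $R'<R$. For large $j$ and every $(y,t)\in(L\times\mathbb R)\cap P_{R'}$, there is $\xi\in L^\perp$ with $(\xi+y,t)\in\mathcal D_j$. Moreover $|\xi|\to0$ uniformly as $j\to\infty$.*

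*Proof.* Let $\Delta_y=\{x+y:|x|\le(R-R')/2\}$. By (R), we can fix $j$ so large that the flow is a small smooth perturbation of $\mathbf C$ near every $\partial\Delta_y\times\{t\}$. By Lemma 2.1(a), it suffices to show that $\Delta_y\times\{t\}$ meets $\mathcal D_j$. As $\mathcal D_j$ is closed, we need this only for a dense set of $(y,t)$ with $t<0$.

The projection to $L\times\mathbb R$ is Lipschitz, and $L\times\mathbb R$ has parabolic dimension $m+2$. So for almost every $t$ and almost every $y$, the set $\Delta_y\times\{t\}$ misses the exceptional set of (F5). By Sard's theorem we may also assume that $y$ is a regular value of the projection to $L$, both on the smooth part of $M^j_t$ and on its smooth triple edges.

Suppose that $\Delta_y\times\{t\}$ misses $\mathcal D_j$. By (F5) and Lemma 2.3, each point of $M_t^j\cap\Delta_y$ has a tangent flow that is either a multiplicity-one plane for negative times or, if $\mathbf C=\mathbf T$, a static $\mathbf Y$. In the first case $M^j_t$ is smooth near the point, by (F4). In the second it is smooth with a triple edge, by the interior statement of Theorem A.

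If $\mathbf C=\mathbf Y$, then $M^j_t\cap\Delta_y$ is a compact one-manifold with three boundary points. This is impossible.

If $\mathbf C=\mathbf T$, then $M_t^j\cap\Delta_y$ is a surface whose triple curves form a compact one-manifold with four endpoints. The set $\partial\Delta_y\setminus M_t^j$ has four regions, and any two are adjacent along regular points. By the separating property they lie in four different components of the complement of $M_t^j$. Hence the four endpoints are adjacent to four different triples of components. But the adjacent triple is constant along a triple curve, and some triple curve joins two of the endpoints. This is a contradiction. ∎

## 4. Linearisation

We first fix notation at a triple edge. For $\mathbf Y$, let $N_i=\langle\mathbf H_i\rangle^\perp$, let $\pi_i$ be the projection onto $N_i$, and put $W=N_1\oplus N_2\oplus N_3$. The map
$$\iota:L^\perp\to W,\qquad \iota\xi=(\pi_1\xi,\pi_2\xi,\pi_3\xi)$$
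is injective, and $\iota^*v=v_1+v_2+v_3$. Let $\Pi=\iota(\iota^*\iota)^{-1}\iota^*$ be the orthogonal projection onto its image.

Using the coordinates $\sigma w_i+y$ on $\mathbf H_i$, a normal field on $\mathbf Y$ becomes a $W$-valued function on $\{\sigma\ge0\}$. The linearised junction conditions are
$$(\mathrm{Id}-\Pi)v=0,\qquad \Pi\,\partial_\sigma v=0\qquad\text{on }\{\sigma=0\}.\tag{4.1}$$

**Proposition 4.1.** *Let $\mathcal M_j\Rightarrow\mathbf C$ in every $P_R$, with $O\in\mathcal D_j$, and let $0<\varepsilon_j\to0$. Suppose that for each $R\ge1$ and all large $j$,*
$$\omega_j(O,R)\le C_0\varepsilon_jR^{1+\alpha},\tag{4.2}$$
$$\omega_j(Z,s)\le C_R\varepsilon_js^{3/4}\qquad(Z\in\mathcal D_j\cap P_R,\ 0<s\le1).\tag{4.3}$$
*Then there is a skew matrix $A$ such that, along a subsequence,*
$$d(\mathcal M_j,e^{\varepsilon_jA}\mathbf C;P_1)=o(\varepsilon_j).$$
*If (4.2) holds with $R^{3/4}$ in place of $R^{1+\alpha}$, one can take $A=0$.*

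*Proof.* **Step 1: the limit.** By (R), the graph functions divided by $\varepsilon_j$ subconverge smoothly off the spine to a normal field $v$, defined for $t\le0$. It solves the heat equation on each face, and $|v|\le C_0R^{1+\alpha}$ on $P_R$ for $R\geq1$. If $\mathbf C=\mathbf T$, then $v$ is smooth up to the edges away from $L$ and satisfies (4.1) there. This follows by dividing the system (7.1) by $\varepsilon_j$.

Suppose that $(\xi_j+y_j,t_j)\in\mathcal D_j$ converges to $(y,t)$. By Lemma 2.1(d), $\xi_j/\varepsilon_j$ is bounded. By (4.3), any subsequential limit $\kappa$ of it satisfies
$$|v-\kappa^\perp|\le Cs^{3/4}\quad\text{on }P_s(y,t),\qquad 0<s\le1.\tag{4.4}$$
Here $\perp$ denotes the normal part on each face, and $C$ is locally uniform in $(y,t)$.

The map $\kappa\mapsto\kappa^\perp$ is injective on $L^\perp$, so $\kappa=\kappa(y,t)$ is determined by $v$. By Lemma 3.1, every $(y,t)$ occurs. Thus on each face $v$ extends continuously to the spine, with value $\kappa^\perp$. Since $O\in\mathcal D_j$, we have $\kappa(O)=0$.

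**Step 2: quadratic estimates for $\mathbf Y$.** Write $\varepsilon=\varepsilon_j$ and $h=\varepsilon^3$, and drop the index $j$. Fix $R$ and $t\in(-R^2,0)$. Constants may depend on $R$ but not on $t$.

Tile $L$ by cubes of side $h$. (If $n=1$, the only cube is a point, of measure $1$.) Let $K$ be a cube meeting $B_R$, with centre $y_K$. Choose $Z=(\xi+y_K,t)\in\mathcal D$ with $|\xi|\le C\varepsilon$. For $h\le s\le1$,
$$\omega(Z,s)/s\le C\varepsilon s^{-1/4}\le C\varepsilon^{1/4}.$$
So (R) applies around $Z$ at all these scales, as well as to the flow itself at unit scale. It follows that $M_t\cap\{y\in K,\ |x|<2\}$ is covered by the ball $B_{Ch}(\xi+y_K)$ and three disjoint multiplicity-one graphs
$$\{\sigma w_i+y+f_i(\sigma,y):\ \xi\cdot w_i+h<\sigma<2,\ y\in K\}\subset M_t,$$
where
$$|f_i|\le C\varepsilon,\qquad |Df_i|\le C\varepsilon(\sigma-\xi\cdot w_i)^{-1/4}.$$
In particular $\int|Df_i|^2\le C\varepsilon^2|K|$. By the area-ratio bound, the ball has mass at most $Ch^n=C\varepsilon^3|K|$.

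Let $\varphi=\chi(|x|)\psi(y)$. Here $\chi$ is a smooth cutoff equal to $1$ on $[0,1]$ and to $0$ on $[3/2,\infty)$, and $\psi\in C_c^\infty(L\cap B_R)$. On the graphs, $\chi(|x|)=\chi(|\sigma|)+O(\varepsilon^2)$. The area formula therefore gives
$$\int_{\{y\in K\}}\varphi^2\,d\mu_t=\Big(\int_K\psi^2\Big)\sum_{i=1}^3\Big(\int_0^\infty\chi^2-\xi\cdot w_i\Big)+O(\varepsilon^2|K|).$$
The terms linear in $\xi$ cancel, because $\sum w_i=0$. Summing over the cubes,
$$\Big|\int\varphi^2\,d\mu_t-\int_{\mathbf Y}\varphi^2\,d\mathcal H^n\Big|\le C\varepsilon^2.\tag{4.5}$$

Let $S$ be the projection onto the tangent plane of $\mu_t$, and $\pi_L$ the projection onto $L$. The same decomposition gives
$$\int_{\{|x|<2,\,|y|<R\}}|S^\perp\pi_L|^2\,d\mu_t\le C\varepsilon^2.\tag{4.6}$$
Also $|S^\perp x|\le C\varepsilon$ where $1\le|x|\le2$. Hence $\int|S^\perp\nabla\varphi|^2d\mu_t\le C\varepsilon^2$.

Brakke's inequality and the perpendicularity of $\vec H$ give
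$$\frac12\int_{t_1}^{t_2}\!\!\int\varphi^2|\vec H|^2\,d\mu_t\,dt\le\mu_{t_1}(\varphi^2)-\mu_{t_2}(\varphi^2)+2\int_{t_1}^{t_2}\!\!\int|S^\perp\nabla\varphi|^2\,d\mu_t\,dt .$$
Since (4.5) is two-sided, we conclude that for every $R$,
$$\int_{-R^2}^0\int_{\{|x|<1,\,|y|<R\}}|\vec H|^2\,d\mu_t\,dt\le C\varepsilon^2.\tag{4.7}$$

**Step 3: the form of $v$ for $\mathbf Y$.** Fix a unit vector $e\in L^\perp$, a function $\psi\in C_c^\infty(L\times(-\infty,0))$, and $\delta\in(0,1/2)$. Apply the first variation formula to $\chi(|x|/\delta)\psi e$ and integrate in time. With $\chi$ and $\chi'$ evaluated at $|x|/\delta$, and using $\nabla_y\psi\cdot e=0$, we get
$$\iint\frac{\psi\chi'}{\delta}\,S\Big(\frac x{|x|}\Big)\cdot e\ d\mu_t\,dt=\iint\chi\,\big(S^\perp\nabla_y\psi-\psi\vec H\big)\cdot e\ d\mu_t\,dt .$$
The right side is supported on a set of measure at most $C\delta$. By (4.6), (4.7) and Cauchy–Schwarz, its absolute value is at most $C\varepsilon\delta^{1/2}$, with $C$ independent of $\delta$.

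On the left side, for fixed $\delta$, we have $S(x/|x|)=w_i+\partial_\sigma f_i+O(\varepsilon^2)$ on the $i$-th graph. There we also have $|x|=\sigma+O(\varepsilon^2)$, and the area element is $1+O(\varepsilon^2)$. The terms $w_i$ cancel. Put $V=v_1+v_2+v_3$ and $g(\sigma)=\iint\psi\,V(\sigma,y,t)\,dy\,dt$. Dividing by $\varepsilon$ and letting $j\to\infty$ gives
$$\Big|\int\delta^{-1}\chi'(\sigma/\delta)\,g'(\sigma)\,d\sigma\Big|\le C\delta^{1/2}.$$
Now $g''=-\iint(\partial_t\psi+\Delta_y\psi)V$ is continuous up to $\sigma=0$, and hence so is $g'$. Letting $\delta\to0$ shows that $g'(0)=0$.

Thus the mollifications of $V$ in $(y,t)$ solve the Neumann problem classically. Hence the even reflection of $V$ is caloric, and so is that of $\Pi v$. By Step 1, $(\mathrm{Id}-\Pi)v$ vanishes continuously at $\sigma=0$, so its odd reflection is caloric.

Ancient caloric functions of subquadratic growth are affine and independent of time. Since $v(O)=0$, we obtain
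$$v_i=\pi_iBy+\sigma b_i,\qquad B:L\to L^\perp\text{ linear},\quad b_i\in N_i,\quad \textstyle\sum b_i=0 .$$
Because $\sum b_i=0$, there is a linear map $A_0$ on the plane spanned by the $w_i$ with $A_0w_i=b_i$. The quadratic form $w\cdot A_0w$ vanishes on three distinct lines of this plane, so it vanishes identically. Therefore $A_0$ extends to a skew map of $L^\perp$, and
$$v=(A_0x+By)^\perp.\tag{4.8}$$

**Step 4: the form of $v$ for $\mathbf T$.** We show that (4.8) holds in this case too. The link of the cross-section of $\mathbf T$ is a complete graph on four vertices in $S^2$, with arcs of length $\theta$. Write a normal field on an oriented arc as $\phi$ times the unit tangent rotated by $90^\circ$ in $S^2$.

If the arcs at a vertex are oriented outwards, (4.1) becomes
$$\phi_1+\phi_2+\phi_3=0,\qquad \phi_1'=\phi_2'=\phi_3'.$$
With these conditions, $\phi\mapsto-\phi''$ is self-adjoint and nonnegative, with discrete spectrum. We determine its eigenvalues $\lambda^2$ with $0\le\lambda<\pi/\theta$.

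For $\lambda=0$, the eigenspace is the cycle space of the graph, which has dimension $3$. It therefore consists exactly of the translation fields $\xi^\perp$.

For $0<\lambda<\pi/\theta$, put $G=\phi'$. This function does not depend on the orientations and is continuous on the graph. It solves $G''=-\lambda^2G$, and its outward derivatives sum to zero at each vertex. It is determined by its vertex values $G_a$, and it determines $\phi$. Its outward derivative at $a$ along the arc $ab$ is $\lambda(G_b-G_a\cos\lambda\theta)/\sin\lambda\theta$. Hence
$$\sum_{b\ne a}G_b=3\cos(\lambda\theta)\,G_a .$$
The adjacency matrix of the graph has eigenvalues $3,-1,-1,-1$. So $\lambda=1$, with multiplicity at most $3$. This eigenspace therefore consists exactly of the rotation fields. (That these are the only homogeneous Jacobi fields of degree one is also shown in [CES].)

Let $r=|x|$. For an eigenfunction $\phi$, let $c(r,y,t)$ be the corresponding Fourier coefficient of $v$. It is locally bounded up to $r=0$, grows at most like $\|X\|^{1+\alpha}$, and solves
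$$\mathcal Lc:=\big(\partial_t-\partial_r^2-r^{-1}\partial_r+\lambda^2r^{-2}-\Delta_y\big)c=0 .$$

If $\lambda\in\{0,1\}$, regard $(r,\vartheta)$ as polar coordinates on $\mathbb R^2$. Then $c\cos\lambda\vartheta$ is a locally bounded caloric function on $(\mathbb R^2\setminus\{0\})\times L$. The codimension-two singularity is removable, so this function is affine and independent of time. For $\lambda=0$, it follows that $c$ is an affine function of $y$. For $\lambda=1$, it follows that $c$ is a multiple of $r$.

If $\lambda\ge\pi/\theta$, choose $\gamma$ with $1+\alpha<\gamma<\pi/\theta$. Note that $\gamma<2$. On the set $\{0<r\le1,\ |y-y_0|\le1,\ t_0-1\le t\le t_0\}$, the function
$$\Phi=r^\gamma+\frac{\lambda^2-\gamma^2}{2m+1}\big(|y-y_0|^2+t_0-t\big)+\eta\log\frac1r\qquad(\eta>0)$$
satisfies $\mathcal L\Phi\ge0$. It tends to $+\infty$ as $r\to0$. On the rest of the parabolic boundary it is bounded below by a positive constant independent of $\eta$. The maximum principle, followed by $\eta\to0$, gives $|c(r,y_0,t_0)|\le Cr^\gamma\sup|c|$, the supremum being over this set. Applying this at scale $R\to\infty$ gives
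$$|c(r,y_0,t_0)|\le Cr^\gamma R^{1+\alpha-\gamma}\to0 .$$

So only $\lambda=0$ and $\lambda=1$ contribute to $v$. Together with $v(O)=0$, this proves (4.8), with $A_0$ skew.

**Step 5: conclusion.** Put $A(x+y)=A_0x+By-B^*x$. Then $A$ is skew and $v=(Ap)^\perp$. If $v$ grows at most like $R^{3/4}$, then $v=0$ and we take $A=0$.

Replace $\mathcal M_j$ by $e^{-\varepsilon_jA}\mathcal M_j$. This changes each $\omega_j(Z,s)$ by at most $C\varepsilon_js$, so the hypotheses persist. The new limit is $v=0$. By (4.4), $|x|=o(\varepsilon_j)$ uniformly on $\mathcal D_j\cap P_2$.

Fix $s\in(0,1)$. On $P_1\cap\{|x|\ge s/2\}$, the distance $d$ to $\mathbf C$ is $o(\varepsilon_j)$, by the smooth convergence in Step 1. By Lemma 3.1, every other point of $P_1$ lies in $P_s(Z)$ for some $Z\in\mathcal D_j\cap P_2$. Hence (4.3) gives
$$d(\mathcal M_j,\mathbf C;P_1)\le C\varepsilon_js^{3/4}+o(\varepsilon_j).$$
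Since $s$ is arbitrary, the proof is complete. ∎

## 5. The Hölder estimate

We now show that hypothesis (4.3) holds automatically.

**Proposition 5.1.** *Let $\mathcal M_j\Rightarrow\mathbf C$ in $P_4$, with $d(\mathcal M_j,\mathbf C;P_4)\le\varepsilon_j$ and $0<\varepsilon_j\to0$. Then there is $C$ such that, for large $j$,*
$$\omega_j(Z,s)\le C\varepsilon_js^{3/4}\qquad(Z\in\mathcal D_j\cap P_1,\ 0<s\le1).$$

*Proof.* For $Z\in\mathcal D_j\cap P_2$ and $s\le1$, Lemma 2.1(d) and (F3) give
$$\omega_j(Z,s)\le C\min(\varepsilon_j,s).\tag{5.1}$$
Put $\rho(Z)=2-\|Z\|$ and
$$\Lambda_j=\sup\Big\{\big(\rho(Z)/s\big)^{3/4}\omega_j(Z,s):\ Z\in\mathcal D_j\cap P_2,\ 0<s\le1\Big\}.$$
By (5.1), $\Lambda_j$ is finite. It suffices to show that $\Lambda_j/\varepsilon_j$ is bounded. Suppose instead that it tends to infinity along a subsequence.

Choose $(Z_j,s_j)$ at which the quantity in braces is at least $\Lambda_j/2$. By (5.1), $\rho(Z_j)/s_j\to\infty$, and in particular $s_j\to0$. Put
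$$\mathcal M'_j=\mathcal M_j^{Z_j,s_j},\qquad \varepsilon_j'=\omega_j(Z_j,s_j)/s_j=\omega'_j(O,1)\in(0,C].$$
Primes refer to the rescaled flows. For each $R$ we have $\rho\ge\rho(Z_j)/2$ on $P_{Rs_j}(Z_j)$ when $j$ is large. The choice of $(Z_j,s_j)$ therefore gives
$$\omega_j'(Z,s)\le4\varepsilon_j's^{3/4}\qquad(Z\in\mathcal D_j'\cap P_R,\ 0<s\le R).\tag{5.2}$$

We claim that, along a subsequence, $\mathcal M'_j\Rightarrow\mathbf C$ in every $P_R$. Let $\mathcal M'$ be a subsequential limit. Its entropy is at most $\Theta_{\mathbf C}$ by Lemma 2.1(b), and its density at $O$ is at least $\Theta_{\mathbf C}$. So it is self-similar.

By (5.2), its support in $P_R$ lies within $CR^{3/4}$ of $\mathbf C$. Self-similarity, with $R\to\infty$, forces the support to lie in $\mathbf C$. As in Lemma 2.1(c), each face has multiplicity $0$ or $1$. The density at $O$ forces all these multiplicities to be $1$. Thus $\mathcal M'=\mathbf C$ for $t<0$.

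To check the condition at time $0$, take $R$ large. In a given face choose $q\in B_R$ whose distance from the other faces is comparable to $R$. By (5.2), the time-zero slice of $\mathcal M_j'$ has a point within $CR^{3/4}$ of $q$. By upper semicontinuity these points subconverge to a point of $\mathbf C$, which must lie in the given open face. By (F4), this proves the claim.

Lemma 2.1(a) now gives $\varepsilon_j'\to0$. By (5.2), Proposition 4.1 applies with $A=0$. It yields $\varepsilon_j'=\omega_j'(O,1)=o(\varepsilon_j')$, a contradiction. ∎

## 6. $C^{1,\alpha}$ regularity

In this section $\mathcal M_j\Rightarrow\mathbf C$ in $P_2$. For $X=(p,t)$ put
$$\beta_j(X,r)=\min_Q\,d(\mathcal M_j,p+Q\mathbf C;P_r(X)),$$
the minimum being over rotations.

**Proposition 6.1.** *We have $\sup\{r^{-1-\alpha}\beta_j(X,r):X\in\mathcal D_j\cap P_{3/2},\ 0<r\le1/4\}\to0$.*

*Proof.* Since $\beta_j$ is monotone in $r$, it suffices to consider dyadic $r$. Suppose the claim fails. Then, along a subsequence, there are $\delta>0$ and $X_j\in\mathcal D_j\cap P_{3/2}$ with $\beta_j(X_j,r)>\delta r^{1+\alpha}$ for some dyadic $r\le1/4$. Let $r_j$ be the largest such $r$. By Lemma 2.1(a), $r_j\to0$.

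Put $\mathcal M_j'=\mathcal M_j^{X_j,r_j}$ and $\varepsilon_j=\delta r_j^\alpha$. For each $i\ge1$ and all large $j$,
$$\beta_j'(O,1)>\varepsilon_j,\qquad \beta_j'(O,2^i)\le\varepsilon_j2^{i(1+\alpha)}.$$
By Lemma 2.2, optimal cones at scales $2^i$ and $2^{i+1}$ differ by a rotation of size at most $C\varepsilon_j2^{i\alpha}$. Rotate so that the optimal cone at scale $2$ is $\mathbf C$. Summing over $i$ gives (4.2).

By Lemma 2.1(c), $\mathcal M_j'\Rightarrow\mathbf C$ in every $P_R$. Proposition 5.1, applied at scale $R$, gives (4.3). Proposition 4.1 now gives $\beta_j'(O,1)=o(\varepsilon_j)$ along a subsequence, a contradiction. ∎

**Proposition 6.2.** *The convergence $\mathcal M_j\to\mathbf C$ is $C^{1,\alpha}$ in $P_1$.*

*Proof.* We drop the index $j$, and let $\delta=\delta_j\to0$ denote a quantity that may be enlarged finitely many times. By Proposition 6.1 and Lemma 2.2, the optimal cones at $X\in\mathcal D\cap P_{3/2}$ converge as $r\to0$. This gives rotations $Q_X$ with
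$$|Q_X-\mathrm{Id}|\le\delta,\qquad d(\mathcal M,p+Q_X\mathbf C;P_r(X))\le\delta r^{1+\alpha}\quad(r\le1/4).\tag{6.1}$$
For each stratum $\Sigma$, put $T_X\Sigma=Q_X\langle\Sigma\rangle$.

*Points of $\mathcal D$.* Let $X=(p,t)$ and $X'=(p',t')$ be two such points, with $t'\le t$, and put $\varrho=\|X-X'\|$. If $\varrho\le1/8$, compare (6.1) on $P_\varrho(X')\subset P_{2\varrho}(X)$. Lemma 2.2 gives
$$|T_X\Sigma-T_{X'}\Sigma|\le C\delta\varrho^\alpha,\qquad\operatorname{dist}(p'-p,T_X\Sigma)\le C\delta\varrho^{1+\alpha}.\tag{6.2}$$
For $\varrho>1/8$, this follows from Lemma 2.1(a).

Taking $\Sigma=L$ shows that at most one point of $\mathcal D$ lies over each $(y,t)$. By Lemma 3.1 there is exactly one, say $(\xi(y,t)+y,t)$. By (6.2), $\xi$ has small $C^{1,\alpha}$ norm.

*The other points.* Let $X=(x+y,t)\in P_{5/4}\setminus\mathcal D$ lie in the support. Let $Z(X)=(z,t)$ be the point of $\mathcal D$ over $(y,t)$, and put $s=s(X)=|x-\xi(y,t)|$.

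If $s\le1/16$, then by (6.1) we may apply (R) on $P_{4s}(Z(X))$. Consider the part of $P_{2s}(Z(X))$ at distance at least $s/4$ from the spine of $z+Q_{Z(X)}\mathbf C$. There the flow is smooth with triple edges. Its faces and edges are graphs over the planes of those of that cone, of functions $f$ with
$$|f|+s|Df|+s^2\big(|D^2f|+|\partial_tf|\big)+s^3|D\partial_tf|\le C\delta s^{1+\alpha}.\tag{6.3}$$
If $s>1/16$, the same description holds near $X$ by (R) for $\mathcal M$ itself.

Label each local face or edge by the unique stratum $\Sigma$ whose span is close to its tangent planes. Let $\Sigma_t$ be the union of the pieces labelled $\Sigma$ and the time-$t$ slice of $\mathcal D$. The local descriptions hold at every scale around every point of $\mathcal D$, so the sets $\Sigma_t$ have the required intersection and boundary relations. At points outside $\mathcal D$, let $T_X\Sigma$ be the tangent plane of $\Sigma_t$.

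We claim that (6.2) holds for any two points $X,X'$ of the space-time track of $\Sigma_t$. Let $X$ be the later one. If $\varrho\le s(X)/10$, the claim follows from (6.3) and Taylor's formula. Otherwise $s(X),s(X')\le C\varrho$. We then pass through the chain $X,Z(X),Z(X'),X'$, using (6.3) for the outer steps and (6.2) for the middle step.

The inequalities (6.2) are the hypotheses of Whitney's extension theorem for the parabolic metric. Thus $\Sigma_t$ lies in the graph over $\langle\Sigma\rangle$ of a function with $C^{1,\alpha}$ norm at most $C\delta$. Finally, the area-ratio bound shows that $\mu_t$ gives no mass to the $m$-dimensional slice of $\mathcal D$. ∎

## 7. Smoothness at a triple edge

We flatten the edge by a pointwise change of variables, in the spirit of the hodograph transform of [KNS, K]. Let
$$P_r^+=\{(s,y,t):s\ge0,\ |(s,y)|<r,\ -r^2<t\le0\},$$
and let $D$ denote derivatives in $(s,y)$. For $u\in W$ put $\tau_i(u)=\frac23\,w_i\cdot(u_1+u_2+u_3)$. Since $\sum_l(\xi\cdot w_l)(w_l\cdot w_i)=\frac32\xi\cdot w_i$, we have $\tau_i(\iota\xi)=\xi\cdot w_i$.

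**Proposition 7.1.** *Let $\mathcal M_j\Rightarrow\mathbf Y$ in $P_2$. For large $j$, the three sheets are parametrised near $O$ by*
$$F_i=sw_i+y+u_i+\tau_i(u)w_i,$$
*where $u:P^+_{1/2}\to W$ is smooth and solves*
$$\begin{aligned}&\partial_tu-\Delta u=\mathcal A(Du)D^2u,\\ &(\mathrm{Id}-\Pi)u=0,\quad\Pi\,\partial_su=\mathcal B(Du)\quad\text{on }\{s=0\}.\end{aligned}\tag{7.1}$$
*Here $\mathcal A$ and $\mathcal B$ are fixed analytic functions with $\mathcal A(0)=0$ and $\mathcal B(Du)=O(|Du|^2)$. Moreover, for every $l$,*
$$\|u\|_{C^l(P_{1/2}^+)}\le C(n,k,l)\,d(\mathcal M_j,\mathbf Y;P_1).$$

*Proof.* Put $p=2n+4$, and apply Proposition 6.2 with some $\alpha\in(1-1/p,1)$. The $i$-th sheet is the part $\{\sigma\ge\xi(y,t)\cdot w_i\}$ of the graph of an $N_i$-valued function $f_i(\sigma,y,t)$, whose $C^{1,\alpha}$ norm is at most $C\delta$.

*The parametrisation.* Define $u$ on $P^+_{3/4}$ by
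$$u_i=f_i\big(s+\tau_i(u),y,t\big),\qquad i=1,2,3.$$
The contraction principle gives a unique solution, and $\|u\|_{C^{1,\alpha}}\le C\delta$. At $s=0$ the solution is $u=\iota\xi$. This is the first boundary condition, and it shows that $F_i(0,y,t)=\xi+y$.

The map $s\mapsto s+\tau_i(u)$ has derivative close to $1$, so $F_i$ parametrises the $i$-th sheet. Implicit differentiation and (6.3) give $|D^2u|+|\partial_tu|\le C\delta s^{\alpha-1}$. Since $(1-\alpha)p<1$, it follows that $\|u\|_{W^{2,1}_p}\le C\delta$.

*The equation.* Let $g_i$ be the metric induced by $F_i$, and put $\mathcal L_i=\partial_t-g_i^{ab}\partial_a\partial_b$. For $s>0$, motion by mean curvature says that
$$\mathcal L_iF_i=\mathcal L_iu_i+\tau_i(\mathcal L_iu)w_i$$
is tangent to the sheet. This vector has no component in $L$, so it is a multiple of $\partial_sF_i$. Hence
$$\mathcal L_iu_i=\frac{\tau_i(\mathcal L_iu)}{1+\tau_i(\partial_su)}\,\partial_su_i .$$
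As $Du$ is small, we can solve for $\partial_tu$. This gives the equation in (7.1).

The inward unit conormal of the $i$-th sheet is an analytic function of $Du$. Its component in $L^\perp$ is $w_i+\partial_su_i+O(|Du|^2)$. By (6.1), the three conormals sum to zero. So $\iota^*\partial_su$ equals an analytic function of $Du$ that vanishes to second order. This is the second boundary condition.

*Linear estimates.* Consider systems of the form
$$\begin{aligned}&\partial_tU-\Delta U=aD^2U+bDU,\\ &(\mathrm{Id}-\Pi)U=0,\quad\Pi\,\partial_sU=cDU\quad\text{on }\{s=0\},\end{aligned}\tag{7.2}$$
with $\|a\|_{C^\alpha}+\|b\|_{L^p}+\|c\|_{C^\alpha}$ small. When $a=b=c=0$, this is the heat equation with Dirichlet conditions for $(\mathrm{Id}-\Pi)U$ and Neumann conditions for $\Pi U$.

The terms involving $a,b,c$ can be absorbed in the $L^p$ estimates for these two problems [LSU, Ch. IV]. Indeed $W^{2,1}_p\subset C^{1,1/2}$, and $C^\alpha$ functions are multipliers on the trace space of $DU$ because $\alpha>1-1/p$. With the usual cutoffs and interpolation, we get, for solutions $U\in W^{2,1}_p$ and $r'<r$,
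$$\|U\|_{W^{2,1}_p(P^+_{r'})}\le C\|U\|_{L^p(P_r^+)}.\tag{7.3}$$
Parabolicity and the complementing condition persist under small perturbations, so the Schauder estimates for systems also apply [LSU, Ch. VII]. Namely, let $l\ge2$, and suppose that $a,b$ are bounded in $C^{l-2,1/2}$ and $c$ is bounded in $C^{l-1,1/2}$. Then solutions $U\in C^{l,1/2}$ satisfy
$$\|U\|_{C^{l,1/2}(P^+_{r'})}\le C\|U\|_{L^\infty(P_r^+)}.\tag{7.4}$$

*Bootstrap.* We shrink the cylinder slightly at each step. A difference quotient of $u$ in $y$, or a backward difference quotient in $t$, is bounded in $L^p$. By the fundamental theorem of calculus it solves a system (7.2). Here $a=\mathcal A(Du)$, the coefficient $c$ is an average of $D\mathcal B$, and $|b|$ is at most $C$ times a translate of $|D^2u|$.

By (7.3), $\partial_yu$ and $\partial_tu$ lie in $W^{2,1}_p\subset C^{1,1/2}$. Solving the equation for $\partial_s^2u$ gives $u\in C^{2,1/2}$.

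Now suppose $u\in C^{l,1/2}$ with $l\ge2$. Applying (7.4) to the same difference quotients gives $\partial_yu,\partial_tu\in C^{l,1/2}$. The equation then gives $u\in C^{l+1,1/2}$. Thus $u$ is smooth, with bounds independent of $j$.

*The linear bound.* The function $u$ itself solves a system (7.2), with $b=0$ and $c=\int_0^1D\mathcal B(\eta Du)\,d\eta$. By (7.4), it remains to bound $\sup_{P^+_{2/3}}|u|$ by a multiple of $d=d(\mathcal M_j,\mathbf Y;P_1)$.

Fix $(y,t)$ and put $s_0=10|u(0,y,t)|$. Recall that $|\partial_su|\le C\delta$. For $s\ge s_0$ we have $|u|\le s/8$, so $|u_i|=\operatorname{dist}(F_i,\mathbf Y)\le d$. At $s=s_0$ this yields $s_0/10\le\sqrt3\,d+C\delta s_0$. Hence $s_0\le Cd$, and $|u|\le Cd$ for all $s$. ∎

Proposition 7.1 proves the interior statement and case 1 of Theorem A, and hence the Corollary. It also gives (R) for $\mathbf T$. Proposition 6.2 for $\mathbf T$ then proves **Theorem B**.

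### Cases 2 and 3 of Theorem A

Fix three small closed balls in $B_1$, each centred on one face of $\mathbf Y$ and disjoint from the other faces. Let $t_j\le0$ be the last time at which $M^j_t$ meets all three balls. By (F4), $t_j\to0$, and case 1 applies with final time $t_j$. So in $B_{3/2}$ the convergence is smooth up to time $t_j$. It suffices to show that $t_j=0$ for large $j$.

Suppose $t_j<0$, and let $X$ be an interior point of a sheet at time $t_j$. We claim that either $X$ is regular, or the support has no points later than $t_j$ in some neighbourhood of $X$.

Indeed, suppose that later support points $X_i$ converge to $X$. Choose $r_i\to0$ with $\|X_i-X\|/r_i\to0$. As $i\to\infty$, the flows $\mathcal M_j^{X_i,r_i}$ converge to the tangent plane at $X$, and their supports contain $O$. So (F4) shows that $X$ is regular.

Both alternatives are open conditions, so on each sheet one of them holds throughout. By the choice of $t_j$, at least one sheet vanishes just after time $t_j$. This contradicts unit regularity, which proves case 2.

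In case 3, the measure $\lim_{t\downarrow t_j}\mu^j_t$ is bounded in $B_1$ by the area measure of the other two sheets. Their union is a Lipschitz graph over an $n$-plane, with area element $2/\sqrt3+o(1)$. So all its Gaussian ratios are at most $2/\sqrt3+o(1)$. Monotonicity, localised with the cutoff $(1-|p|^2-2n(t-t_j))_+^3$ as in [E], gives
$$\Theta(\mathcal M_j,O)\le 2/\sqrt3+o(1)<3/2 .$$
This contradiction completes the proof of **Theorem A**. ∎

## 8. Proof of Theorem C

Let $E_1,\dots,E_N$ be the components of $\mathbb R^{n+1}\setminus\Gamma$. Stuvard and Tonegawa [ST2, Theorem A and §2.3], refining [KT], construct an integral Brakke flow $\mathcal M$ with $\mu_0=\mathcal H^n\llcorner\Gamma$, together with disjoint phases $E_i(t)$. They have these properties:

* $E_i(0)=E_i$, and the space-time track of each phase is relatively open in $\mathbb R^{n+1}\times[0,\infty)$.
* $M_t=\mathbb R^{n+1}\setminus\bigcup_iE_i(t)$ for $t>0$.
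* Wherever the flow has unit density, $\mu_t$ is the area measure of the union of the reduced boundaries $\partial^*E_i(t)$ for almost every $t$.

By the last property, the two sides of a regular point lie in different phases. So $\mathcal M$ is separating.

We now adapt the initial-time blow-up of [SW]. Let $t_j\downarrow0$ and $p_j\in\Gamma\cup M_{t_j}$. By (F3), $\operatorname{dist}(p_j,\Gamma)\le\sqrt{2nt_j}$. Translate $p_j$ to $0$ and dilate parabolically by $t_j^{-1/2}$, obtaining flows $\mathcal M_j$ for $t\ge0$.

Along a subsequence, their initial data converge in $C^1$ to a congruent copy $\mathbf C'$ of a hyperplane, $\mathbf Y$ or $\mathbf T$. The flows converge to a flow $\mathcal M'$ starting from $\mathbf C'$. Extend $\mathcal M'$ by the static flow $\mathbf C'$ for $t<0$. The result is a separating integral Brakke flow. By monotonicity its entropy is at most $\Theta_{\mathbf C'}$, the density of $\mathbf C'$ on its spine.

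We claim that $\mathcal M'$ is static. Fix $t'>0$, and take two points at distance greater than $\sqrt{2nt'}$ from $\mathbf C'$, in different components of its complement. Any two such components share a face, so for large $j$ the two points start in different phases of $\mathcal M_j$. By (F3), they remain in these phases up to time $t'$. Hence the segment between them meets $M^j_{t'}$, and by upper semicontinuity it meets $M'_{t'}$.

Let $p'$ be a point of the spine of $\mathbf C'$. The previous paragraph shows that
$$(\mathcal M')^{(p',t'),R}\Rightarrow\mathbf C'-p'\qquad\text{as }R\to\infty .$$
By Lemma 3.1, $\mathcal M'$ has a point of density at least $\Theta_{\mathbf C'}$ at time $t'$. (If $\mathbf C'$ is a hyperplane, any point of $M'_{t'}$ will do.) By (F2), $\mathcal M'$ is backwardly self-similar about this point. Since it equals $\mathbf C'$ for all $t<0$, it equals $\mathbf C'$ for all $t<t'$. This proves the claim.

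By (F4), Theorem A or Theorem B, the convergence $\mathcal M_j\to\mathbf C'$ is locally $C^{1,\alpha}$ for $t>0$. In particular, for large $j$, the flow $\mathcal M$ is a Plateau flow near $(p_j,t_j)$. The sequence $(p_j,t_j)$ was arbitrary, so $\mathcal M$ is a Plateau flow on some interval $(0,t_*)$. The convergence at rescaled time $1$ is the asserted attainment of $\Gamma$. ∎
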